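# Multilevel substructuring preconditioner of almost linear complexity for heterogeneous time-harmonic Maxwell problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the cost of solving edge element discretizations of the three-dimensional time-harmonic Maxwell equations with heterogeneous coefficients and large wavenumber $k$. For Nédélec elements of any fixed order on a Cartesian mesh with $N$ cells, we construct a multilevel substructuring preconditioner with which the Richardson iteration and GMRES gain a factor of five per step. One step takes $\rho\mathcal V N(\rho N)^{o(1)}$ arithmetic operations, where $1/(\rho k)$ bounds the discrete inf-sup constant from below and $\mathcal V$ measures the variation of the medium. For piecewise Lipschitz media with interfaces and perfect conductors of bounded area, $\mathcal V=O(\log N)$. In the nontrapping regime $\rho=O(1)$, the cost is therefore almost linear, even with a fixed number of unknowns per wavelength. The coefficients may have any sign, the conductors may have any topology, and perfectly matched layers are allowed. For smooth media in this regime, it follows that the differential equation itself can be solved to any algebraic accuracy in $O(k^{3+\delta})$ operations, for every $\delta>0$.

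## 1. Introduction

This paper concerns the cost of solving the time-harmonic Maxwell problem

$$\nabla\times(\nu\nabla\times u)-k^2\varepsilon u=f,\qquad \nu=\nu(x),\quad \varepsilon=\varepsilon(x),\tag{1.1}$$

in three dimensions when the wavenumber $k$ is large. Such problems occur in radar scattering, photonics and microwave imaging. A mesh that resolves the wavelength has $N\gtrsim k^3$ cells, the system matrix is indefinite, and nested dissection [16] takes $O(N^2)$ operations. It is a long-standing question whether a cost close to $N$ can be guaranteed in heterogeneous media, as it can for coercive problems.

The positive-definite counterpart of (1.1) is much better understood [21]. Ma and Zhang [27] showed that the multiscale spectral generalized finite element method (MS-GFEM) yields exponentially convergent reduced models and two-level Schwarz preconditioners for it, with rough coefficients and general topology. They name (1.1) as the next goal. A positive-definite solver can precondition the normal equations of (1.1), but the resulting iteration bound is the reciprocal of the inf-sup constant, which is of order $k$ even without trapping. The cost is then $kN$, or $N^{4/3}$ at a fixed number of unknowns per wavelength. Time-domain iterations [1] and the convergent Born series [29] likewise need a number of sweeps over the mesh that grows with $k$.

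Many methods aim to remove this factor. Adding absorption [12] gives a wavenumber-robust preconditioner if the shift is of order $k$ [15], whereas the theory of multigrid and Schwarz methods with standard coarse spaces needs a shift of order $k^2$ [5, 8]. Wavenumber-robust iteration counts are known for two-level Schwarz methods for the Helmholtz equation with MS-GFEM, GenEO and other coarse spaces [6, 14, 26]. Their coarse problems grow with $k$, and no near-linear bound is given for solving them. Sweeping preconditioners [31] perform very well in experiments, and Schwarz methods with perfectly matched layers have been analyzed for a fixed number of subdomains [13]. Nearly optimal algorithms exist in two special settings: directional multipole summation for homogeneous media [11], and wave atoms for the time-dependent wave equation in smooth periodic media [9]. On the negative side, Augenstein [2] showed that a solver for general Maxwell problems with exponent below $4/3$ would improve the best known bound for general sparse linear systems. To our knowledge, no almost linear bound has been proved for (1.1), or for its scalar analogue, in piecewise Lipschitz media at high frequency.

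The purpose of this paper is to prove such a bound; see Theorem 4.1. The method rests on a trade-off between absorption and geometry. If an artificial absorption of relative size $t$ is added, the coefficients may be changed by a fraction of $t$. A Lipschitz medium can then be replaced by one that is constant on cubes of side about $t$. Eliminating the interiors of these cubes leaves about $n^2/t$ unknowns on the skeleton, where $n=N^{1/3}$. On the other hand, the problem with absorption $t$ is solved by about $s$ solves with absorption $st$. Starting from $t\approx1/k$, the level with absorption $t$ is visited about $tk$ times. Every level therefore costs about $kn^2\lesssim N$, provided that a visit costs no more than the size of the skeleton.

This proviso is the main difficulty, because the absorption and the change of coefficients both act in the volume. We meet it by never forming the iterates. Inside a cube they satisfy a constant-coefficient recurrence, so they are determined by the history of their traces. The boundary values needed for the next step are obtained from this history by fast summation of rational functions.

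Several ingredients are borrowed. The step between two absorptions is the shifted iteration of [12, 15, 29]. Balancing the number of visits against the size of a level goes back to algebraic multilevel iteration [3] and is central in [30]. Partial solution of separable problems appears in [4], fast rational summation in [17], and elimination along a tree of boxes in [16, 18]. The use of trace histories parallels convolution quadrature [25]. What is new is their combination with a hierarchy of coefficient approximations tied to the absorption, and the complexity bound that results.

Section 2 contains the problem formulation and some preliminaries. In Section 3 we define the preconditioner and prove its convergence. Section 4 is devoted to its complexity and to the consequences for the continuous problem.

## 2. Problem formulation, notation, and preliminaries

### 2.1. Model problem and finite element discretization

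Let $\widehat\Omega=(0,1)^3$ be divided into $N=n^3$ cubic elements of side $h=1/n$, where $n\ge2$ is a power of two. The domain $\Omega$ is the interior of an arbitrary union of closed elements. Its complement is a perfect conductor.

Fix $r\ge1$. For a union $D$ of elements, $\mathbf Q_h(D)$ is the complex Nédélec space with local space $\mathbb Q_{r-1,r,r}\times\mathbb Q_{r,r-1,r}\times\mathbb Q_{r,r,r-1}$ [28, Chapter 6]. The subspace $\mathbf Q_{h,0}(D)$ consists of the fields whose zero extension lies in $\mathbf H(\mathrm{curl};\mathbb R^3)$. We use the basis dual to the standard moments on edges, faces and elements, scaled to unit $L^2$ norm.

Let $\nu$ and $\varepsilon$ be diagonal complex matrices. Let $c(x)\in\mathbb C^6$ collect the diagonal entries of $\nu$ and $-\varepsilon$; it acts by componentwise multiplication and is measured in the maximum norm. Set

$$\mathcal Du=(\nabla\times u,\;ku),\qquad \|u\|_k=\|\mathcal Du\|_{L^2(\Omega)},\qquad a(u,v)=(c\,\mathcal Du,\mathcal Dv)_{L^2(\Omega)}.$$

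The discrete problem is to find $u_h\in\mathbf Q_{h,0}(\Omega)$ such that

$$a(u_h,v)=\langle f,v\rangle\qquad\text{for all }v\in\mathbf Q_{h,0}(\Omega).\tag{2.1}$$

We write it as $Au_h=f$. A prime denotes the space of antilinear functionals. Operator norms refer to $\|\cdot\|_k$ and its dual norm.

**Assumption 2.1.**

(i) $c$ is measurable, $\|c\|_{L^\infty}\le1$, and $1\le k\le\pi rn$.

(ii) A number $\rho\ge1$ is given such that $\|A^{-1}\|\le K:=\rho k$.

The bound on $c$ is a normalization, and the bound on $k$ asks for two unknowns per wavelength $2\pi/k$. No sign is imposed, so Cartesian perfectly matched layers are included. The scaling in (ii) is that of nontrapping problems, for which the continuous analogue of $\rho$ is bounded in $k$; see [7] and Section 4.4.

*Remark 2.2.* Suppose that $\nu\ge\nu_0>0$ is real and $\operatorname{Im}\varepsilon\ge\sigma/k$ with $0<\sigma\le1$. The imaginary and real parts of $a(u,u)$ give
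$$\sigma k\|u\|_{L^2}^2\le|a(u,u)|,\qquad \nu_0\|\nabla\times u\|_{L^2}^2\le|a(u,u)|+k^2\|u\|_{L^2}^2 .$$
Hence (ii) holds with $\rho=3/(\nu_0\sigma)$ on every mesh and every domain. This is the shift of order $k$ mentioned in the introduction.

We consider dyadic cubes $Q\subset\widehat\Omega$ of side $H_Q\ge h$. Such a cube is *cut* if it contains elements both inside and outside $\Omega$. For $Q\subset\Omega$ let

$$\operatorname{osc}(Q)=\max_{1\le i\le6}\big(\operatorname{osc}_Q\operatorname{Re}c_i+\operatorname{osc}_Q\operatorname{Im}c_i\big)\le4,$$

where $\operatorname{osc}_Q$ is the essential supremum minus the essential infimum over $Q$. Put $\operatorname{osc}(Q)=4$ if $Q$ is cut, and $\operatorname{osc}(Q)=0$ if $Q$ lies outside $\Omega$. The *variation of the medium* is

$$\mathcal V=1+\sum_{H_Q>h}H_Q^2\operatorname{osc}(Q).\tag{2.2}$$

This is a dyadic form of the oscillation seminorm in [23]. There are $H^{-3}$ cubes of side $H$, so summing over the scales gives the following bounds.

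- Suppose that, for every $H$, at most $C_*H^{-2}$ cubes of side $H$ are cut or meet a material interface, and that $c$ is $C_*$-Lipschitz on each remaining cube in $\Omega$. Then $\mathcal V\le 1+CC_*\log n$. The material interfaces need not be fitted by the mesh.
- If $\Omega=\widehat\Omega$ and $c$ is Hölder continuous with exponent $\alpha<1$, then $\mathcal V=O(n^{1-\alpha})$.
- In all cases $\mathcal V\le4n$.

We count exact arithmetic operations and comparisons, with roots of unity available. The input consists of the element matrices, the load vector, and the mean values and ranges of the coefficients on each element. Until Section 4.4, $C$ denotes constants that depend only on $r$.

### 2.2. Preliminaries

We first double the system to make it Hermitian. Let $X=\mathbf Q_{h,0}(\Omega)^2$ with the product norm. For a coefficient $\tilde c$ and $t\in\mathbb R$, define $A[\tilde c,t]:X\to X'$ by

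$$\langle A[\tilde c,t]u,v\rangle=(\tilde c\,\mathcal Du_2,\mathcal Dv_1)+(\overline{\tilde c}\,\mathcal Du_1,\mathcal Dv_2)-it\big[(\mathcal Du_1,\mathcal Dv_1)+(\mathcal Du_2,\mathcal Dv_2)\big].\tag{2.3}$$

This operator is real-linear in $(\tilde c,t)$, and its first two terms form a Hermitian form. Therefore

$$\|A[\tilde c,t]\|\le\|\tilde c\|_{L^\infty}+|t|,\qquad |\langle A[\tilde c,t]u,u\rangle|\ge |t|\,\|u\|_k^2.\tag{2.4}$$

The operator $\mathcal A:=A[c,0]$ maps $(u_1,u_2)$ to $(Au_2,A^*u_1)$. Hence $\|\mathcal A\|\le1$ and $\|\mathcal A^{-1}\|\le K$.

The next lemma evaluates the solution of a periodic problem on a plane without visiting the volume. Its proof uses the summation technique of [17].

**Lemma 2.3.** *Let $q\ge2$ be a power of two. Let $T$ be an invertible operator on functions $u:(\mathbb Z/q\mathbb Z)^3\to\mathbb C^b$ of the form*
$$(Tu)(x)=\sum_{|d|_\infty\le1}T_d\,u(x+d).$$
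*If $f$ is supported on a plane $x_i=\mathrm{const}$, then $T^{-1}f$ can be evaluated on any plane $x_j=\mathrm{const}$ in $Cb^Cq^2\log^2q$ operations.*

*Proof.* Let $Z$ be the set of $q$th roots of unity. The symbol $\widehat T(z)=\sum_dT_dz^d$ is invertible for $z\in Z^3$, and $z_1z_2z_3\widehat T(z)$ has degree at most two in each variable. By Cramer's rule, $\widehat T(z)^{-1}=P(z)/\Delta(z)$, where $P$ is a matrix polynomial and $\Delta$ is a scalar polynomial without zeros on $Z^3$. Both have degree at most $2b$ in each variable. Their coefficients are found by evaluation and interpolation in $Cb^C$ operations.

By translation and symmetry, assume that $f$ is supported on $x_1=0$ and that $j\in\{1,2\}$. The discrete Fourier transform $\hat f$ then depends only on $(z_2,z_3)$. The two-dimensional transforms of $T^{-1}f$ on the planes $x_2=y$ and $x_1=y$ are, respectively,

$$\frac1q\sum_{z_2\in Z}z_2^{\,y}\frac{P(z)}{\Delta(z)}\hat f(z_2,z_3)\qquad\text{and}\qquad\Big(\frac1q\sum_{z_1\in Z}z_1^{\,y}\frac{P(z)}{\Delta(z)}\Big)\hat f(z_2,z_3).$$

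Fix $z_3$. In each case we must evaluate, at all points of $Z$, a sum of $q$ rational functions of one variable ($z_1$ in the first case, $z_2$ in the second). Each has degree at most $2b$ and a scalar denominator without zeros on $Z$.

Add these functions in pairs along a binary tree, multiplying polynomials by the FFT. This gives a single fraction of degree at most $2bq$ in $Cb^Cq\log^2q$ operations. Its denominator has no zeros on $Z$. Evaluate numerator and denominator on $Z$ by the FFT, and divide. There are $q$ values of $z_3$, and the two-dimensional transforms cost $Cbq^2\log q$. ∎

## 3. Multilevel substructuring: coefficient reduction and preconditioning

### 3.1. A hierarchy of absorbing problems

Fix an integer $s\ge2$. Define absorptions and tolerances by

$$t_j=\frac{s^j}{8K},\qquad\tau_j=\frac{t_j}{4s},\qquad j=0,\dots,J,$$

where $J$ is the least integer with $\tau_J\ge1$. Then $J\ge2$, and

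$$s^{J-2}<32K,\qquad 1\le t_J<4s^2.\tag{3.1}$$

For $j<J$, build a tree $\mathscr T_j$ of dyadic cubes as follows. Start from $\widehat\Omega$, and split a cube $Q$ into its eight children whenever $H_Q>h$ and $\operatorname{osc}(Q)>\tau_j$. In $\mathscr T_J$, split exactly the cut cubes. Then $\mathscr T_{j+1}\subset\mathscr T_j$, and no leaf of any tree is cut. Leaves outside $\Omega$ carry no unknowns and are ignored in what follows.

For $j<J$, let $c_j$ equal the mean of $c$ on each leaf of $\mathscr T_j$ that is larger than an element. On leaves that are single elements, let $c_j=c$. Finally let $c_J=0$. The operator on level $j$ is

$$A_j=A[c_j,t_j].$$

**Lemma 3.1.** *For $0\le j\le J$,*
$$\|c-c_j\|_{L^\infty}\le\tau_j,\qquad\|A_j\|\le1+t_j\le5s^2,\qquad\|A_j^{-1}\|\le1/t_j .$$
*The areas $|\mathscr T_j|:=\sum_{Q\in\mathscr T_j}H_Q^2$ satisfy*
$$|\mathscr T_j|\le2\mathcal V/\tau_j\quad(j<J),\qquad|\mathscr T_J|\le\mathcal V.\tag{3.2}$$

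*Proof.* The first three bounds follow from the construction, (2.4) and (3.1). Splitting $Q$ adds $2H_Q^2$ to the area. For $j<J$, every split cube satisfies $\operatorname{osc}(Q)>\tau_j$, so $|\mathscr T_j|\le1+2(\mathcal V-1)/\tau_j$, and $\tau_j<1$. For $j=J$, every split cube has $\operatorname{osc}(Q)=4$. ∎

For a dyadic cube $Q\subset\Omega$, set $X^0(Q)=\mathbf Q_{h,0}(Q)^2$. Let $X_j^0$ be the direct sum of these spaces over the leaves of $\mathscr T_j$. Note that $X_j^0\subset X_{j+1}^0$.

The *skeleton* $\Gamma_j$ is the set of basis functions of $X$ that do not belong to $X_j^0$. It has at most $Cn^2|\mathscr T_j|$ members. The *trace* of $u\in X$ on $\Gamma_j$ is the vector of its coefficients in these basis functions. A functional is *supported on* $\Gamma_j$ if it vanishes on $X^0_j$; it is then stored by its values on $\Gamma_j$.

### 3.2. The multilevel preconditioner

Let $R_j:X'\to X_j^0$ be the Galerkin solution operator of $A_j$ in $X_j^0$. It consists of independent Dirichlet problems on the leaves. By (2.4), $\|R_j\|\le1/t_j$, so that

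$$\|I-R_jA_j\|,\ \|I-A_jR_j\|\le2+1/t_j\le10K.\tag{3.3}$$

Since $R_jA_jR_j=R_j$, we have

$$A_j^{-1}=R_j+(I-R_jA_j)\,A_j^{-1}\,(I-A_jR_j).\tag{3.4}$$

We replace the middle factor by an approximation $M_j$ and set

$$B_j=R_j+(I-R_jA_j)\,M_j\,(I-A_jR_j).\tag{3.5}$$

The factor $I-A_jR_j$ produces functionals supported on $\Gamma_j$, and the factor $I-R_jA_j$ sees only traces. Hence $B_j$ depends only on the *skeleton block* $G_j$ of $M_j$, which maps a functional $g$ supported on $\Gamma_j$ to the trace of $M_jg$.

For any choice of $M_j$, the following properties hold.

- **(P1)** For every $f\in X'$, the residual $f-A_jB_jf$ is supported on $\Gamma_j$.
- **(P2)** $B_jA_jw=w$ for all $w\in X_j^0$.
- **(P3)** If $g$ is supported on $\Gamma_j$, then the trace of $B_jg$ on $\Gamma_j$ is $G_jg$.

Indeed, (P1) follows from $A_j(I-R_jA_j)=(I-A_jR_j)A_j$, (P2) from $R_jA_jw=w$, and (P3) from $R_jg=0$.

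On the last level, $A_J=-it_JE$, where $E$ is the Gram operator of $\|\cdot\|_k$. Let $S$ be the Schur complement of the matrix of $E$ onto $\Gamma_J$. By the inverse inequality, the spectrum of that matrix, and hence that of $S$, lies in $[C^{-1}k^2,C(k^2+n^2)]$. Put

$$\eta=\frac1{20s^3},\qquad L=\lceil12s\log(26Ks)\rceil.$$

Chebyshev iteration provides a polynomial $\pi_J$ of degree at most $C(1+n/k)\log s$ with $|1-\lambda\pi_J(\lambda)|\le\eta$ on this interval.

**Definition 3.2 (Multilevel preconditioner).** Let $G_J=(i/t_J)\,\pi_J(S)$. For $j=J-1,\dots,0$, let $M_jg=u^L$, where

$$u^0=0,\qquad u^\ell=u^{\ell-1}+B_{j+1}(g-A_ju^{\ell-1}),\quad\ell=1,\dots,L.\tag{3.6}$$

On every level, $B_j$ is given by (3.5). The preconditioner $B$ for (2.1) maps $f$ to the second component of $B_0(f,0)$.

**Theorem 3.3.** *Under Assumption 2.1, $\|I-BA\|\le1/5$. Hence the iteration $u^{m+1}=u^m+B(f-Au^m)$ satisfies*
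$$\|u^m-u_h\|_k\le5^{-m}\|u^0-u_h\|_k .$$
*GMRES for $BAu=Bf$, in the inner product of $\|\cdot\|_k$, reduces the preconditioned residual by a factor of at least $5^{m}$ in $m$ steps.*

*Proof.* We show by downward induction that

$$\|A_j^{-1}-B_j\|\le\eta.\tag{3.7}$$

Let $\mathcal H$ be the extension of minimal norm $\|\cdot\|_k$ from $\Gamma_J$. Then
$$A_J^{-1}-B_J=(i/t_J)\,\mathcal H\big(S^{-1}-\pi_J(S)\big)\mathcal H^*.$$
Since $\mathcal H$ is an isometry for the norm induced by $S$, and $t_J\ge1$, this gives (3.7) for $j=J$.

Suppose that (3.7) holds for $j+1$. We have $\tau_j+\tau_{j+1}\le t_j/2$, so (2.4) and Lemma 3.1 give $\|A_{j+1}-A_j\|\le t_{j+1}-t_j/2$. Consequently,

$$\|I-B_{j+1}A_j\|\le\|A_{j+1}^{-1}\|\,\|A_{j+1}-A_j\|+\eta\|A_j\|\le1-\frac1{2s}+\frac1{4s}=1-\frac1{4s}.$$

By (3.6), $A_j^{-1}-M_j=(I-B_{j+1}A_j)^LA_j^{-1}$. Subtracting (3.5) from (3.4) and using (3.3), we obtain

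$$\|A_j^{-1}-B_j\|\le(10K)^2\cdot8K\,e^{-L/(4s)}\le\frac{800K^3}{(26Ks)^3}\le\eta.$$

This proves (3.7).

Next, $\|A_0-\mathcal A\|\le t_0+\tau_0\le1/(7K)$. A Neumann series gives $\|A_0^{-1}\|\le7K/6$. Therefore

$$\|I-B_0\mathcal A\|\le\|A_0^{-1}\|\,\|A_0-\mathcal A\|+\eta\le\tfrac16+\tfrac1{160}<\tfrac15.$$

Since $\mathcal A(0,u)=(Au,0)$, the field $u-BAu$ is the second component of $(I-B_0\mathcal A)(0,u)$. The bound for GMRES follows by using the residual polynomial $(1-\lambda)^m$. ∎

## 4. Almost linear complexity

If (3.6) were carried out on the whole mesh, one application of $B$ would sweep the mesh at least $K$ times. The main result of this paper is that exactly the same operator can be applied at a much lower cost. Put

$$\Lambda=\sqrt{\log(32K)\,\log\log(32K)},$$

so that $e^{C\Lambda}=K^{o(1)}$ as $K\to\infty$.

**Theorem 4.1.** *Let Assumption 2.1 hold, and choose $s=\lceil e^\Lambda\rceil$. Then $B$ can be set up and applied in at most*

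$$C\,\rho\,\mathcal V\,N\,(\log N)^2\,e^{C\Lambda}\tag{4.1}$$

*operations, where $C$ depends only on $r$. If $\Omega=\widehat\Omega$, the bound improves to*

$$CN\log N+C\rho k\,\mathcal V\,N^{2/3}(\log N)^2e^{C\Lambda}.\tag{4.2}$$

*Consequently, if $\rho\mathcal V\le N^{o(1)}$, then (2.1) is solved to relative error $\epsilon\in(0,1)$ in the norm $\|\cdot\|_k$ with $N^{1+o(1)}\log(2/\epsilon)$ operations.*

For bounded $\rho$, this gives the cost $N^{1+o(1)}$ in piecewise Lipschitz media and $N^{1+(1-\alpha)/3+o(1)}$ in Hölder media of exponent $\alpha$. For arbitrary bounded coefficients it gives $N^{4/3+o(1)}$.

The proof relies on two lemmas. The first concerns a dyadic cube $Q\subset\Omega$ with $m^3$ elements. A *slab* of $Q$ is a layer of $m\times m$ elements. Let
$$F=A[c',t'],\qquad F_1=A[c'',t''],$$
where $c'$ and $c''$ are constant on $Q$ and $t'>0$. We seek $w^1,\dots,w^\ell\in\mathbf Q_h(Q)^2$, with prescribed coefficients on $\partial Q$, such that

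$$\langle Fw^i-F_1w^{i-1},v\rangle=\langle f^i,v\rangle\quad\text{for all }v\in X^0(Q),\quad i=1,\dots,\ell,\qquad w^0=0.\tag{4.3}$$

By (2.4), this system has a unique solution.

**Lemma 4.2 (Partial solution on a cube).** *Suppose that the loads $f^i$ vanish on all basis functions except those attached to at most nine slabs. Then the solution of (4.3) can be evaluated on any nine slabs in $C\ell^Cm^2\log^2(2m)$ operations. For $\ell=1$ and an arbitrary load, the whole solution can be computed in $Cm^3\log(2m)$ operations.*

If $m=1$, the same bounds hold for variable $c'$ and $c''$ by dense elimination. We use this for leaves that are single elements.

**Lemma 4.3 (Skeleton recursion).** *For $j<J$, the operator $G_j$ can be applied with $L$ applications of $G_{j+1}$ and at most $CL^Cn^2|\mathscr T_j|\log^2(2n)$ further operations.*

These lemmas are proved in Sections 4.1 and 4.2, and the theorem in Section 4.3.

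### 4.1. Proof of the partial solution lemma

Subtract from each $w^i$ the finite element function with the prescribed boundary coefficients and zero interior coefficients. This makes the boundary data homogeneous and adds loads on the six boundary slabs only.

Let $\mathbb T$ be the torus formed by eight reflected copies of $Q$, with its mesh of $(2m)^3$ elements. For $\mu=1,2,3$, let $\mathsf r_\mu$ be the reflection in a face of $Q$ normal to the $\mu$th axis. Let $\sigma_\mu$ be its pullback on vector fields: it composes the field with $\mathsf r_\mu$ and changes the sign of the $\mu$th component.

The map $\sigma_\mu$ preserves the periodic Nédélec space. Each of the six components of $\mathcal D\sigma_\mu u$ equals the same component of $(\mathcal Du)\circ\mathsf r_\mu$, up to a sign that depends only on the component. The forms (2.3) couple only equal components. With constant coefficients, they are therefore invariant under $\sigma_\mu$.

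Call $u$ *odd* if $\sigma_\mu u=-u$ for all $\mu$. The tangential trace of an odd field vanishes on $\partial Q$, and restriction to $Q$ maps the odd finite element fields bijectively onto $\mathbf Q_{h,0}(Q)$. Let $\Pi=\prod_\mu(I-\sigma_\mu)/2$ be the projection onto odd fields, and define periodic loads by

$$\langle\tilde f^i,v\rangle=8\,\langle f^i,(\Pi v)|_Q\rangle.$$

Consider the system (4.3) on $\mathbb T$ with these loads. It is block triangular. Its diagonal blocks are invertible by the argument for (2.4), since $t'>0$ and $k>0$. Its solution is odd by uniqueness. Testing with odd fields shows that its restriction to $Q$ solves (4.3).

Assign each edge and face of the periodic mesh to one adjacent element, in a translation-invariant way. The periodic system then has the form in Lemma 2.3, with $q=2m$ and $b\le C\ell$. The loads $\tilde f^i$ are supported on a bounded number of planes, namely those belonging to the given slabs and their reflections. The solution is wanted on a bounded number of planes. Lemma 2.3 and superposition give the first assertion.

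The second assertion follows by diagonalizing the periodic system with the three-dimensional FFT. ∎

### 4.2. Proof of the skeleton recursion

We first pass from one skeleton to the next.

**Lemma 4.4.** *Let $j<J$, and let $f$ be supported on $\Gamma_j$. The trace of $B_{j+1}f$ on $\Gamma_j$ can be computed with one application of $G_{j+1}$ and $Cn^2|\mathscr T_j|\log^2(2n)$ further operations.*

*Proof.* Let $\mathscr R$ be the set of cubes that are split in $\mathscr T_j$ but not in $\mathscr T_{j+1}$. Each of them lies in $\Omega$ and is contained in a leaf of $\mathscr T_{j+1}$ that is larger than an element. Thus $c_{j+1}$ is constant on each $Q\in\mathscr R$, and $X^0(Q)\subset X^0_{j+1}$.

Let $\Sigma_Q$ be the set of basis functions in $X^0(Q)$ that are not interior to any child of $Q$. They lie on the three midplanes of $Q$. The sets $\Sigma_Q$, $Q\in\mathscr R$, partition $\Gamma_j\setminus\Gamma_{j+1}$.

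*Upward pass.* Starting with $f$, visit the cubes of $\mathscr R$ in order of increasing size. At $Q$, store the restriction $f_Q$ of the current functional to $X^0(Q)$. Let $w_Q\in X^0(Q)$ solve the Dirichlet problem for $A_{j+1}$ with load $f_Q$, and subtract $A_{j+1}w_Q$ from the current functional.

This subtraction removes all entries interior to $Q$ and otherwise changes only entries on $\partial Q$. By induction, $f_Q$ is therefore supported on $\Sigma_Q$. To update the entries on $\partial Q$, we need $w_Q$ only on the six boundary slabs, so Lemma 4.2 applies.

At the end we have a functional
$$f'=f-A_{j+1}\sum_{Q\in\mathscr R}w_Q$$
supported on $\Gamma_{j+1}$. By (P2), $u:=B_{j+1}f=\sum_Qw_Q+B_{j+1}f'$. By (P3), the trace of $u$ on $\Gamma_{j+1}$ is $G_{j+1}f'$.

*Downward pass.* Visit the cubes of $\mathscr R$ in order of decreasing size. When $Q$ is reached, the coefficients of $u$ on $\partial Q$ are known. By (P1), the function
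$$u-\sum_{Q'\in\mathscr R,\;Q'\subsetneq Q}w_{Q'}$$
solves the Dirichlet problem for $A_{j+1}$ in $Q$ with load $f_Q$. It has the same coefficients as $u$ on $\partial Q$ and on $\Sigma_Q$. Lemma 4.2 therefore gives the coefficients of $u$ on $\Sigma_Q$.

Each cube costs $C(nH_Q)^2\log^2(2n)$ operations, and summation over $Q$ completes the proof. ∎

*Proof of Lemma 4.3.* Let $g$ be supported on $\Gamma_j$, and let $u^\ell$ be the iterates (3.6). We compute only their traces on $\Gamma_j$; the trace of $u^L$ is $G_jg$.

Put $E_j=A_{j+1}-A_j$. We use (P1) on level $j+1$, the inclusion $X_j^0\subset X_{j+1}^0$, and the fact that $g$ vanishes on $X_j^0$. Together they give

$$\langle A_{j+1}u^\ell-E_ju^{\ell-1},v\rangle=0\qquad\text{for all }v\in X_j^0,\quad\ell=1,\dots,L.\tag{4.4}$$

Note that (4.4) holds exactly, although $B_{j+1}$ is only an approximate inverse.

Suppose that the traces of $u^1,\dots,u^{\ell-1}$ are known. Let $\tilde u\in X$ have the same trace as $u^{\ell-1}$ and satisfy (4.4) in place of $u^\ell$. Define

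$$f=g+E_ju^{\ell-1}-A_{j+1}\tilde u=(g-A_ju^{\ell-1})-A_{j+1}(\tilde u-u^{\ell-1}).\tag{4.5}$$

The first expression shows that $f$ is supported on $\Gamma_j$. Since $\tilde u-u^{\ell-1}\in X_j^0\subset X^0_{j+1}$, the second expression, (P2) and (3.6) give

$$u^\ell=\tilde u+B_{j+1}f.\tag{4.6}$$

It remains to compute $f$. Let $Q$ be a leaf of $\mathscr T_j$. Either $Q$ is a single element, or both $c_j$ and $c_{j+1}$ are constant on $Q$. By (4.4), the restrictions of $u^1,\dots,u^{\ell-1},\tilde u$ to $Q$ solve (4.3) with $F=A_{j+1}$, $F_1=E_j$, zero loads, and known boundary coefficients.

Lemma 4.2 thus yields $u^{\ell-1}$ and $\tilde u$ on the six boundary slabs of $Q$ in $CL^C(nH_Q)^2\log^2(2n)$ operations. Every basis function in $\Gamma_j$ is supported in boundary slabs of leaves. Hence the first expression in (4.5) gives $f$ by elementwise assembly.

By (4.6) and Lemma 4.4, the trace of $u^\ell$ now follows with one application of $G_{j+1}$. Summing the work over the leaves and over $\ell=1,\dots,L$ proves the lemma. ∎

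### 4.3. Proof of Theorem 4.1

Let $W_j$ be the cost of applying $G_j$. A product with $S$ requires one Dirichlet problem with zero load on each leaf of $\mathscr T_J$, evaluated on the boundary slabs. By Lemma 4.2, (3.2) and the bound on the degree of $\pi_J$,

$$W_J\le C(1+n/k)(\log s)\,n^2\,\mathcal V\log^2(2n).$$

By Lemma 4.3 and (3.2), for $j<J$,

$$W_j\le LW_{j+1}+CL^Cn^2\,\mathcal V\,\tau_j^{-1}\log^2(2n).$$

Now $L^j/\tau_j=32Ks\,(L/s)^j$, and (3.1) gives $L^J\le32Ks^2(L/s)^J$. Moreover, $2s\le L$. Unrolling the recursion, we find

$$W_0\le CL^C\,(L/s)^J\,K(1+n/k)\,n^2\,\mathcal V\log^2(2n).\tag{4.7}$$

For $s=\lceil e^\Lambda\rceil$ we have
$$\log(L/s)\le C\log\log(32K),\qquad J\le2+\frac{\log(32K)}{\Lambda}.$$
Hence $L^C(L/s)^J\le e^{C\Lambda}$. By Assumption 2.1(i), $K(1+n/k)=\rho(k+n)\le C\rho n$. So $W_0$ is bounded by (4.1).

If $\Omega=\widehat\Omega$, then $\Gamma_J$ is empty and $W_J=0$. The factor $1+n/k$ then drops out of (4.7), which gives the second term of (4.2).

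By (3.5), applying $B_0$ to a general functional takes one application of $G_0$, two applications of $R_0$, and two products with $A_0$. By the second part of Lemma 4.2, all but the first cost $CN\log N$ in total.

For the setup, the means and oscillations of all dyadic cubes are obtained in $CN$ operations. The tree $\mathscr T_j$ is then built in $Cn^2|\mathscr T_j|$ operations, which is within the bounds already obtained. No further precomputation is needed.

The last assertion follows from Theorem 3.3, since $\rho\le N^{o(1)}$ implies $e^{C\Lambda}=N^{o(1)}$. ∎

*Remark 4.5.* The same proof applies to the Helmholtz equation with Dirichlet conditions. One takes tensor-product Lagrange elements, $\mathcal Du=(\nabla u,ku)$, and $\sigma_\mu u=u\circ\mathsf r_\mu$.

### 4.4. Extension to the continuous problem

Theorem 4.1 assumes discrete stability. For smooth media we now derive it from the stability of (1.1), on meshes that are only slightly finer than the wavelength. The argument is a duality argument in the manner of Schatz; see [22] and [28, Chapter 7] for such arguments with edge elements. In this subsection, $\|\cdot\|$ is the $L^2$ norm, and $\mathbb T$ is the torus formed by eight reflected copies of $\widehat\Omega$.

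**Assumption 4.6.** Assumption 2.1(i) holds and $\Omega=\widehat\Omega$. The diagonal entries of $\nu$ and $\varepsilon$ have real parts at least $c_0>0$. Their even extensions are bounded in every $C^m(\mathbb T)$, uniformly in $k$. There is $\rho_0\ge1$ such that

$$\|u\|_k\le\rho_0k\sup_{v\in\mathbf H_0(\mathrm{curl};\Omega)}\frac{|a(u,v)|}{\|v\|_k}\qquad\text{for all }u\in\mathbf H_0(\mathrm{curl};\Omega).$$

Since $a(u,v)=a(\bar v,\bar u)$, the problem and its adjoint are both well posed with this bound. We call $f$ *$k$-oscillatory* if its odd extension satisfies $\|f\|_{H^m(\mathbb T)}\le C_mk^m\|f\|$ for all $m$. Constants may now depend also on $c_0$, on the smoothness bounds, and on the $C_m$.

**Lemma 4.7.** *Let Assumption 4.6 hold.*

(a) *Suppose that $kh\le1$ and that $f$ is $k$-oscillatory. Then the solution $w$ of the problem, or of its adjoint, satisfies*
$$\inf_{w_h\in\mathbf Q_{h,0}(\Omega)}\|w-w_h\|_k\le C\rho_0(kh)^r\|f\|.$$

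(b) *If $\rho_0k(kh)^r$ is sufficiently small, then Assumption 2.1(ii) holds with $\rho=C\rho_0$.*

*Proof.* (a) Stability gives $\|w\|_k\le\rho_0\|f\|$. The odd extension of $w$ solves (1.1) on $\mathbb T$. With $y=k^{-1}\nu\nabla\times w$, we have

$$\nabla\times w=k\nu^{-1}y,\qquad\nabla\cdot(\varepsilon w)=-k^{-2}\nabla\cdot f,\qquad\nabla\times y=k\varepsilon w+k^{-1}f,\qquad\nabla\cdot(\nu^{-1}y)=0.$$

These div–curl systems are elliptic, because $\varepsilon$ and $\nu^{-1}$ have positive-definite real parts. Hence

$$\|w\|_{H^{m+1}}+\|y\|_{H^{m+1}}\le C\big(k\|w\|_{H^m}+k\|y\|_{H^m}+k^{-1}\|f\|_{H^m}+k^{-2}\|f\|_{H^{m+1}}\big).$$

By induction, $\|w\|_{H^m}\le C\rho_0k^{m-1}\|f\|$ for $m\le r+1$. The error of the Nédélec interpolant in $\|\cdot\|_k$ is at most $Ch^r(k\|w\|_{H^r}+\|w\|_{H^{r+1}})$, which proves (a). The adjoint problem has conjugate coefficients and is treated identically.

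(b) Let $v_h\in\mathbf Q_{h,0}(\Omega)$, and put $\gamma=\|Av_h\|_{\mathbf Q_{h,0}(\Omega)'}$. Write $v_h=z_h+\nabla p_h$ for its discrete Helmholtz decomposition, which is orthogonal in $L^2$. Then $\|z_h-\nabla p_h\|_k=\|v_h\|_k$. Young's inequality gives

$$\operatorname{Re}a(v_h,z_h-\nabla p_h)\ge\tfrac{c_0}2\|v_h\|_k^2-Ck^2\|z_h\|^2 ,$$

and so $\|v_h\|_k\le C\gamma+Ck\|z_h\|$.

Let $z$ be the divergence-free part of $v_h$ in the continuous Helmholtz decomposition. Since the cube is convex, the standard estimate $\|z-z_h\|\le Ch\|\nabla\times v_h\|$ holds [19, Section 4]. Let $z_\flat$ be the $L^2$ projection of $z$ onto the divergence-free Maxwell eigenfunctions of the cube with frequency at most $\theta k$. Then $\|z-z_\flat\|\le(\theta k)^{-1}\|\nabla\times v_h\|$. For a fixed large $\theta$ and small $kh$, it follows that

$$\|v_h\|_k\le C\gamma+Ck\|z_\flat\|.\tag{4.8}$$

The odd extension of $z_\flat$ is a trigonometric polynomial with frequencies at most $\theta k$, so $z_\flat$ is $k$-oscillatory. Let $w$ solve $a(v,w)=k^2(v,z_\flat)$ for all $v\in\mathbf H_0(\mathrm{curl};\Omega)$. Let $w_h$ be its orthogonal projection onto $\mathbf Q_{h,0}(\Omega)$ with respect to $\|\cdot\|_k$. By stability and (a),

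$$k^2\|z_\flat\|^2=a(v_h,w)\le\gamma\|w_h\|_k+\|v_h\|_k\|w-w_h\|_k\le C\rho_0k^2\|z_\flat\|\big(\gamma+(kh)^r\|v_h\|_k\big).$$

Insert this into (4.8) and absorb the last term. The result is $\|v_h\|_k\le C\rho_0k\gamma$. ∎

**Theorem 4.8.** *Let the coefficients satisfy Assumption 4.6 with $\rho_0$ bounded independently of $k\ge2$, and let $f$ be $k$-oscillatory. For all $\delta,\beta>0$, one can choose $r$ and $n$ such that an approximation $\tilde u$ of the solution $u$ of (1.1) with*

$$\|u-\tilde u\|_k\le Ck^{-\beta}\|f\|$$

*is computed from the element data in $Ck^{3+\delta}$ operations. The constant $C$ does not depend on $k$.*

*Proof.* Fix $r>3(1+\beta)/\delta$. Let $n$ be the least power of two above $C_1k^{1+(1+\beta)/r}$, with $C_1$ large. Then $k(kh)^r\le C_1^{-r}k^{-\beta}$, so Lemma 4.7(b) gives $\rho\le C$. Galerkin orthogonality and Lemma 4.7(a) yield

$$\|u-u_h\|_k\le(1+K)\inf_{w_h}\|u-w_h\|_k\le Ck^{-\beta}\|f\|.$$

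Since $\|u_h\|_k\le\rho\|f\|$, Theorem 3.3 shows that $O(\log k)$ iterations from zero reach the same accuracy. Finally, $\mathcal V\le C\log n$ and $N\le Ck^{3+3(1+\beta)/r}$, so Theorem 4.1 gives the stated cost. ∎

## 5. Conclusions

We have shown that edge element discretizations of the high-frequency Maxwell equations in piecewise Lipschitz media can be solved in almost linear time whenever their stability constant has the nontrapping size. In general, the cost bound grows essentially linearly with the stability constant and linearly with the variation of the medium. The proof uses no ray tracing, no low-rank approximation, and no assumption on the topology.

The result has three limitations. First, the mesh is Cartesian and the material tensors are diagonal. Second, it is an asymptotic operation count in exact arithmetic: the constants are large, and we have neither analyzed rounding errors nor tested an implementation. In floating point, the rational summation in Lemma 2.3 would have to be replaced by a one-dimensional multipole method such as [10]. Third, nothing is gained for media that vary strongly on the mesh scale throughout the volume. In view of [2], some restriction of this kind is to be expected. For media with structure far below the wavelength, it would be natural to combine the present hierarchy with the local model reduction of [20, 24, 27].

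## References

[1] D. Appelö, F. Garcia, and O. Runborg, *WaveHoltz: iterative solution of the Helmholtz equation via the wave equation*, SIAM J. Sci. Comput., 42 (2020).

[2] Y. Augenstein, *Maxwell's equations are universal for sparse linear algebra*, arXiv:2610.38913, 2026.

[3] O. Axelsson and P. S. Vassilevski, *Algebraic multilevel preconditioning methods I*, Numer. Math., 56 (1989).

[4] A. Banegas, *Fast Poisson solvers for problems with sparsity*, Math. Comp., 32 (1978).

[5] M. Bonazzoli, V. Dolean, I. G. Graham, E. A. Spence, and P.-H. Tournier, *Domain decomposition preconditioning for the high-frequency time-harmonic Maxwell equations with absorption*, Math. Comp., 88 (2019).

[6] T. Chaumont-Frelet, V. Dolean, M. Fry, I. G. Graham, and M. Langer, *Spectral coarse spaces based on indefinite operators: the $H_k$-GenEO method*, arXiv:2605.31552, 2026.

[7] T. Chaumont-Frelet, A. Moiola, and E. A. Spence, *Explicit bounds for the high-frequency time-harmonic Maxwell equations in heterogeneous media*, J. Math. Pures Appl., 179 (2023).

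[8] P.-H. Cocquet and M. J. Gander, *How large a shift is needed in the shifted Helmholtz preconditioner for its effective inversion by multigrid?*, SIAM J. Sci. Comput., 39 (2017).

[9] L. Demanet and L. Ying, *Wave atoms and time upscaling of wave equations*, Numer. Math., 113 (2009).

[10] A. Dutt, M. Gu, and V. Rokhlin, *Fast algorithms for polynomial interpolation, integration, and differentiation*, SIAM J. Numer. Anal., 33 (1996).

[11] B. Engquist and L. Ying, *Fast directional multilevel algorithms for oscillatory kernels*, SIAM J. Sci. Comput., 29 (2007).

[12] Y. A. Erlangga, C. Vuik, and C. W. Oosterlee, *On a class of preconditioners for solving the Helmholtz equation*, Appl. Numer. Math., 50 (2004).

[13] J. Galkowski, S. Gong, I. G. Graham, D. Lafontaine, and E. A. Spence, *Convergence of overlapping domain decomposition methods with PML transmission conditions applied to nontrapping Helmholtz problems*, arXiv:2404.02156, 2024.

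[14] J. Galkowski, E. A. Spence, and P.-H. Tournier, *Two-level hybrid Schwarz preconditioners with preasymptotic piecewise-polynomial coarse spaces for the high-frequency Helmholtz equation*, arXiv:2610.11774, 2026.

[15] M. J. Gander, I. G. Graham, and E. A. Spence, *Applying GMRES to the Helmholtz equation with shifted Laplacian preconditioning: what is the largest shift for which wavenumber-independent convergence is guaranteed?*, Numer. Math., 131 (2015).

[16] A. George, *Nested dissection of a regular finite element mesh*, SIAM J. Numer. Anal., 10 (1973).

[17] A. Gerasoulis, *A fast algorithm for the multiplication of generalized Hilbert matrices with vectors*, Math. Comp., 50 (1988).

[18] A. Gillman, A. H. Barnett, and P.-G. Martinsson, *A spectrally accurate direct solution technique for frequency-domain scattering problems with variable media*, BIT, 55 (2015).

[19] R. Hiptmair, *Finite elements in computational electromagnetism*, Acta Numer., 11 (2002).

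[20] M. Hauck, C. Ma, and D. Peterseim, *Local approximation of A-harmonic functions and the super-localization conjecture*, arXiv:2610.25230, 2026.

[21] R. Hiptmair and J. Xu, *Nodal auxiliary space preconditioning in H(curl) and H(div) spaces*, SIAM J. Numer. Anal., 45 (2007).

[22] T. Chaumont-Frelet, J. Galkowski, and E. A. Spence, *Sharp error bounds for edge-element discretisations of the high-frequency Maxwell equations*, arXiv:2408.04507, 2024.

[23] G. Keller, *Generalized bounded variation and applications to piecewise monotonic transformations*, Z. Wahrsch. Verw. Gebiete, 69 (1985).

[24] C. Ma, *A unified framework for multiscale spectral generalized FEMs and low-rank approximations to multiscale PDEs*, arXiv:2311.08761, 2023.

[25] C. Lubich, *Convolution quadrature and discretized operational calculus I*, Numer. Math., 52 (1988).

[26] C. Ma, C. Alber, R. Scheichl, and Y. Zhang, *Two-level restricted additive Schwarz preconditioner based on multiscale spectral generalized FEM for heterogeneous Helmholtz problems*, J. Sci. Comput. (2025).

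[27] C. Ma and Y. Zhang, *Multiscale model reduction and two-level Schwarz preconditioner for H(curl) elliptic problems*, arXiv:2506.07381, 2025.

[28] P. Monk, *Finite Element Methods for Maxwell's Equations*, Oxford University Press, 2003.

[29] G. Osnabrugge, S. Leedumrongwatthanakun, and I. M. Vellekoop, *A convergent Born series for solving the inhomogeneous Helmholtz equation in arbitrarily large media*, J. Comput. Phys., 322 (2016).

[30] D. A. Spielman and S.-H. Teng, *Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems*, SIAM J. Matrix Anal. Appl., 35 (2014).

[31] P. Tsuji, B. Engquist, and L. Ying, *A sweeping preconditioner for time-harmonic Maxwell's equations with finite elements*, J. Comput. Phys., 231 (2012).
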